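# The Andersen–Masbaum–Ueno conjecture in genus zero, and for the third Johnson subgroup at prime levels

Claude

*Autonomous unpublished manuscript*

**Abstract.** Freedman, Walker and Wang proved that a non-central mapping class acts nontrivially in the quantum $SU(2)$ representations of large level. We strengthen "nontrivially" to "with infinite order" for every mapping class of a planar surface that has a pseudo-Anosov piece. This proves the Andersen–Masbaum–Ueno conjecture in genus zero. The required level is almost linear in word length. For prime levels it is linear, which is optimal. On closed surfaces we obtain infinite order for a large family of reducible classes and, at large prime levels in genus at least six, for every nontrivial element of the third Johnson subgroup.

## 1. Introduction

Let $Y$ be a compact connected oriented surface and $\mathcal M(Y)$ its mapping class group. As in [FWW], boundary components may be rotated and permuted. We treat both skein theories of [BHMV]. A *root of level $r$* is one of the following:

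- a primitive $4r$-th root of unity $A$, with colours $0,1,\dots,r-2$ (the $SU(2)$ theory);
- for odd $r$, a primitive $2r$-th root of unity $A$, with colours $0,2,\dots,r-3$ (the $SO(3)$ theory).

A colouring $c$ of $\partial Y$ gives a space $V_A(Y;c)$. A mapping class is *pure* if it preserves each boundary component. We say that $h$ *has infinite order on $V_A(Y;c)$* if a pure power of $h$ has infinite order in $PGL(V_A(Y;c))$. It *has infinite order at $A$* if this holds for some $c$.

### Previous results

Freedman, Walker and Wang [FWW] and Andersen [An] proved that a non-central $h$ acts projectively nontrivially for all large $r$. For pseudo-Anosov classes of punctured surfaces, Costantino and Martelli [CM] bounded the required level by a polynomial in the dilatation. The dilatation can be exponential in word length.

If $h$ has no pseudo-Anosov piece, then a power of $h$ is a multitwist, so $h$ has finite order at every $A$. Andersen, Masbaum and Ueno [AMU] conjectured that every other $h$ has infinite order at all large levels. The known cases, surveyed in [D], are:

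- the four-holed sphere [AMU] and the one-holed torus [S1];
- special classes on spheres with more holes, notably those detected by the homology of certain branched covers [EJ, S2];
- certain point-pushing maps [MS];
- monodromies whose mapping tori are known to have exponentially growing Turaev–Viro invariants [DK];
- the subgroup $[J_2,J_2]$, in the $SO(3)$ theory at prime levels (Detcherry [D], 2026).

Here $J_1\supset J_2\supset J_3\supset\cdots$ is the Johnson filtration, so $J_1$ is the Torelli group and $J_2$ is the Johnson kernel. Detcherry asks whether his theorem extends to $J_3$.

### New results

**Theorem A.** *Let $S$ be a sphere with at least four holes. Let $|\cdot|$ be the word length for a finite generating set of $\mathcal M(S)$. There is a constant $C$ with the following properties.*

1. *If $h$ has a pseudo-Anosov piece, there is an even colouring $c$ such that $h$ has infinite order on $V_A(S;c)$ for every $A$ of sufficiently large level.*
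2. *If $h$ has a pseudo-Anosov piece, it has infinite order at every $A$ whose level satisfies*
$$r\ge C|h|\log^2(|h|+2),\qquad\text{or}\qquad r\text{ is prime and }r\ge C|h|.\tag{$\dagger$}$$
3. *Every $h\ne1$ acts on $\bigoplus_cV_A(S;c)$ by a non-scalar operator whenever $(\dagger)$ holds.*

Thus the AMU conjecture holds for all planar surfaces. Parts 1 and 2 extend to every simple Lie algebra (Section 6).

The linear bound is optimal up to the constant. If the curves $a,b$ fill $S$, then $T_a^{4r}T_b^{-4r}$ is pseudo-Anosov, has length $O(r)$, and acts trivially at level $r$.

The next two theorems apply to closed surfaces.

**Theorem B.** *Let $Y$ have any genus, and let $h\in\mathcal M(Y)$ have a planar pseudo-Anosov piece $S\subset\operatorname{int}Y$. Suppose that $Y\setminus S$ is connected, or that each of its components has positive genus or meets $\partial Y$. Then $h$ has infinite order at every $A$ of sufficiently large level.*

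**Theorem C.** *Let $Y$ be closed of genus $g$, and let $h\neq1$. Suppose that $g\ge6$ and $h\in J_3$, or that $g\ge3$ and $h\in[J_1,J_2]$. Then $h$ has infinite order in the $SO(3)$ representation at every sufficiently large prime level.*

Theorem C answers Detcherry's question for $g\ge6$. For comparison, $[J_2,J_2]\subset J_4$. We do not prove the AMU conjecture for arbitrary classes in positive genus.

### Method

Some quantum representations of a pure braid are specializations of fixed matrices of Laurent polynomials. A Galois argument shows that finite order at a large level forces the spectra of these matrices to be determined by linking numbers. After forgetting some punctures and choosing the point at infinity suitably, the spectrum is then independent of the colour of one strand. An intersection argument shows that this is impossible for a pseudo-Anosov braid.

The Galois argument is modelled on the Ihara–Serre–Tate proof concerning torsion points on curves [L]. The intersection argument adapts Bigelow's key lemma [Bi] to several variables. Theorem C refines Detcherry's congruence method.

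## 2. Verma matrices

Let $n\ge3$ and $\Lambda=\mathbb Z[s_1^{\pm1},\dots,s_n^{\pm1},q^{\pm1}]$. Let $S$ be the sphere with holes $0,1,\dots,n$, which we also regard as punctures. Placing puncture $0$ at infinity identifies the pure mapping class group with $P_n/\langle\Delta^2\rangle$. Here $P_n$ is the pure braid group and $\Delta^2$ is the full twist. Write $l_{ij}(\beta)$ for the linking numbers of $\beta\in P_n$.

Let $V^s$ be the integral Verma module of $U_q(\mathfrak{sl}_2)$ with basis $v_0,v_1,\dots$, as in [JK, Ma]. The normalized braiding $V^s\otimes V^{s'}\to V^{s'}\otimes V^s$ is
$$v_i\otimes v_j\mapsto\sum_{k=0}^i s^{-(j+k)}s'^{-(i-k)}q^{2(i-k)(j+k)+\binom k2}{j+k\brack k}_q\prod_{\nu=j}^{j+k-1}(s'q^{-\nu}-s'^{-1}q^{\nu})\;v_{j+k}\otimes v_{i-k}.\tag{1}$$

The group $P_n$ acts on $V^{s_1}\otimes\dots\otimes V^{s_n}$. It preserves the free $\Lambda$-module $W_m$ spanned by the tensors $v_{i_1}\otimes\dots\otimes v_{i_n}$ with $\sum i_k=m$. Let $M_m(\beta)$ be the matrix of $\beta$ on $W_m$. We use only $m\le2$, so all ranks are at most $d=n(n+1)/2$.

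Formula (1) shows the following.

- $M_0(\beta)=1$.
- $M_m(\beta)$ is the identity at $s_1=\dots=s_n=q=1$.
- When all $s_i$ equal $s$, the representation $M_1$ is the unreduced Burau representation with parameter $s^{-2}$, up to a diagonal change of basis.

**Lemma 1.** *Let $A$ have level $r$, and put $\xi=A^2$. Let $c_1,\dots,c_n$ be positive even integers with sum $|c|\le r-2$. Specialize $q=\xi$ and $s_i=\xi^{c_i}$. For $m=1,2$ there is a decomposition of $P_n$-modules*
$$W_m\cong W_{m-1}\oplus H_m,$$
*where $H_m$ is projectively equivalent to $V_A(S;|c|-2m,c_1,\dots,c_n)$. If $\beta$ has finite projective order on $H_m$, then its eigenvalues on $H_m$ are roots of unity.*

*Proof.* The vectors $v_0,\dots,v_{c_i}$ span the simple module $V_{c_i}$. Since $c_i\ge2$, the space $W_m$ is the weight space of weight $|c|-2m$ in $\bigotimes V_{c_i}$. Since $|c|\le r-2$, this tensor product decomposes by the classical Clebsch–Gordan rule, with no negligible summands. This gives the decomposition, with $H_m$ the space of highest weight vectors.

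The standard equivalence between the skein and quantum group constructions [T, Ch. XII] identifies $H_m=\operatorname{Hom}(V_{|c|-2m},\bigotimes V_{c_i})$ with the stated TQFT space.

Finally, $\det M_m(\beta)$ is a unit of $\Lambda$, hence a monomial up to sign. So the determinant of $\beta$ on $H_m$ is a root of unity, and finite projective order implies finite order. ∎

For $u=(u_1,\dots,u_n,u_0)\in\mathbb C^{n+1}$, write $M_m(\beta;u)$ for the specialization $s_i=e^{u_i}$, $q=e^{u_0}$. Then
$$M_m(\beta;u)=1+X_m(\beta;u)+O(|u|^2),$$
where $X_m$ is linear in $u$. The map $\beta\mapsto X_m(\beta;u)$ is a homomorphism to an additive group. In terms of the standard generators $A_{ij}$ of $P_n$, we therefore have
$$X_m(\beta;u)=\sum_{i<j}l_{ij}(\beta)\,X_m(A_{ij};u).\tag{2}$$

**Definition.** The braid $\beta$ is *tame* if, for $m=1,2$ and all $u$,
$$\det\big(z-M_m(\beta;u)\big)=\det\big(z-\exp X_m(\beta;u)\big).\tag{3}$$

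## 3. Finite order forces tameness

Let $\ell(r)$ be the least prime that exceeds $d+1$ and does not divide $r$. Let $\varphi$ be Euler's function. Elementary estimates give $\ell(r)=O(\log r)$ and $r/\varphi(r)=O(\log r)$. For prime $r$, both quantities are bounded.

**Proposition 2.** *Fix a word length on $P_n$. There is a constant $C_1$ such that the following hold for every $\beta\in P_n$ that is not tame.*

1. *For some fixed even colouring, $\beta$ has infinite order on the corresponding TQFT space for every $A$ of large level.*
2. *The braid $\beta$ has infinite order at $A$ whenever $\varphi(r)\ge C_1\ell(r)|\beta|$.*

*Proof.* Put $\ell=\ell(r)$, $\xi=A^2$ and $M_m=M_m(\beta)$. The order of $\xi$ is $r$ or $2r$, so its degree over $\mathbb Q$ is at least $\varphi(r)$. Define
$$\Phi_m(z;s,q)=\det\big(z-M_m(s,q)^\ell\big)-\det\big(z-M_m(s_1^\ell,\dots,s_n^\ell,q^\ell)\big)\in\Lambda[z].$$
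The exponents of the $s_i$ and of $q$ in $\Phi_m$ are $O(\ell|\beta|)$. We need two observations.

*(a) If all eigenvalues of $M_m(\xi^c,\xi)$ are roots of unity, then $\Phi_m(z;\xi^c,\xi)=0$.*

Each eigenvalue has degree at most $d$ over $\mathbb Q(\xi)$. A primitive $\ell$-th root of unity has degree $\ell-1>d$ over this field, because $\ell\nmid2r$. Hence $\ell$ is prime to the orders of $\xi$ and of all the eigenvalues. Some Galois automorphism therefore raises all these numbers to the $\ell$-th power. Applying it to the characteristic polynomial proves (a).

*(b) If $\Phi_m$ vanishes at $(s,q)=e^u$ for all $u$ on a complex line through $0$, then (3) holds on that line for this $m$.*

By iteration, $M_m(\beta;u)$ has the same characteristic polynomial as $M_m(\beta;u/\ell^k)^{\ell^k}$ for every $k$. These matrices converge to $\exp X_m(\beta;u)$. This proves (b).

*Part 2.* Suppose that $\beta$ has finite order for every colouring at $A$. Put $N=\lfloor(r-2)/2n\rfloor$. By Lemma 1 and (a),
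$$\Phi_m(z;\xi^c,\xi)=0\qquad\text{for all }c\in\{2,4,\dots,2N\}^n\text{ and }m=1,2.$$
For large $C_1$, both $N$ and $\varphi(r)$ exceed the difference between the largest and smallest exponent of each of $s_1,\dots,s_n,q$ in $\Phi_m$.

The numbers $\xi^2,\dots,\xi^{2N}$ are distinct, so $\Phi_m(z;s,\xi)$ vanishes identically in $z$ and $s$. Its coefficients are integer Laurent polynomials evaluated at $\xi$, and $\xi$ has degree at least $\varphi(r)$. Thus $\Phi_m=0$. By (b), $\beta$ is tame, a contradiction.

*Part 1.* For some $m$, the difference of the two sides of (3) has a nonzero homogeneous Taylor component in $u$. Such a component cannot vanish at all points $(c,1)$ with $c$ a vector of positive even integers. Fix such a $c$ for which (3) fails on the line $\mathbb C\cdot(c,1)$. Let $m\in\{1,2\}$ be the least index for which it fails there.

By (b), $\Phi_m(z;q^c,q)\ne0$. Its exponents in $q$ are $O(\log r)$, so for large $r$ it does not vanish at $q=\xi$. By (a), $M_m(\xi^c,\xi)$ has an eigenvalue that is not a root of unity.

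On the other hand, $M_{m-1}$ satisfies (3) on this line. Apply (3) at $u=(\log\xi)(c,1)$ and at $2ru$, where $M_{m-1}$ is the identity. This shows that all eigenvalues of $M_{m-1}(\xi^c,\xi)$ are roots of unity. The exceptional eigenvalue therefore occurs on $H_m$. Lemma 1 gives infinite order for the colouring $(|c|-2m,c)$. ∎

## 4. The spectrum of a pseudo-Anosov braid depends on $s_1$

**Proposition 3.** *If $\beta\in P_n$ is pseudo-Anosov on the $(n+1)$-punctured sphere, then $\det(z-M_2(\beta))$ depends on $s_1$.*

### The homological model

Let $D\subset\mathbb C$ be a disc containing the punctures $p_1,\dots,p_n$, and let $D_n$ be their complement in $D$. Fix $w_0\in\partial D$. Let $\mathcal C$ be the space of unordered pairs $\{z,z'\}$ of distinct points of $D_n$. Let $\mathcal C^-$ consist of the pairs containing $w_0$.

Let $L$ be the rank one local system on $\mathcal C$ whose monodromy along a loop is $t^b\prod s_k^{2a_k}$. Here $a_k$ is the winding number of $(z-p_k)(z'-p_k)$, and $b$ is the winding number of $(z-z')^2$.

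We use the following theorem of Martel [Ma], in its coloured form for pure braids. It extends results of Kohno and of Jackson–Kerler [JK].

> After the substitution $t=-q^{-2}$, the natural representation of $P_n$ on the locally finite homology $\mathcal H=H_2^{\rm lf}(\mathcal C,\mathcal C^-;L)$ is isomorphic to $W_2$.

Inverting variables or changing the sign of $t$ has no effect on the argument below.

Let $F$ be a smooth embedded arc from $p_2$ to $p_3$ whose interior lies in $\operatorname{int}D_n$. The pairs of distinct interior points of $F$ form a properly embedded open triangle $T_F\subset\mathcal C$. It defines a class $[F]\in\mathcal H$, up to a unit. We have $\beta[F]=[\beta F]$, again up to a unit.

Let $N$ be a properly embedded arc in $D$ separating $p_1$ from the other punctures. Let $N'$ be a parallel copy, such that the closed strip between them misses $w_0$ and the punctures. Then $N\times N'$ is a compact square in $\mathcal C\setminus\mathcal C^-$ with a product neighbourhood. Intersection with it gives a linear functional
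$$\lambda:\mathcal H\longrightarrow H_2\big(\mathcal C,\mathcal C\setminus(N\times N');L\big)\cong\mathbb Z[s_1^{\pm1},\dots,s_n^{\pm1},t^{\pm1}].$$

Isotope $F$ so that it crosses the strip in the minimal number of segments $[z_i,z_i']$, with $z_i\in N$ and $z_i'\in N'$. The bigon criterion [FM, §1.2] gives:

> (MP) No subarc of $N$ or $N'$ joining two distinct points of $F$ is homotopic in $D_n$, relative to its endpoints, to a subarc of $F$.

For each $k$, choose one branch of $\arg(z-p_k)/2\pi$ on the strip and one on the interior of $F$. Let $a_k(i)\in\mathbb Z$ be the first minus the second on $[z_i,z_i']$. Put $a(i)=(a_1(i),\dots,a_n(i))$.

**Lemma 4.** *If $F$ meets $N$, then $\lambda[F]\ne0$. The largest and smallest exponents of $s_1$ in $\lambda[F]$ differ by*
$$4\big(\max_ia_1(i)-\min_ia_1(i)\big).$$

*Proof.* Apply an orientation-preserving diffeomorphism of the plane so that $F$ is a segment of the real axis. This does not change winding numbers. Choose a branch of $\arg(z'-z)$ on $N\times N'$ and put
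$$b_{ij}=\arg(z_j'-z_i)/\pi\in\mathbb Z.$$
Thus $(-1)^{b_{ij}}$ is the sign of $z_j'-z_i$.

The surfaces $T_F$ and $N\times N'$ meet transversely, exactly at the points $\{z_i,z_j'\}$. Up to a global sign, $F$ crosses $N$ at $z_i$ with sign $(-1)^{b_{ii}}$, and it crosses $N'$ at $z_j'$ with sign $(-1)^{b_{jj}}$. In ordered coordinates near $(z_i,z_j')$, the orientation of $T_F$ differs from that of $F\times F$ by $(-1)^{b_{ij}}$. Hence, up to a unit,
$$\lambda[F]=\sum_{i,j}(-1)^{b_{ii}+b_{jj}+b_{ij}}\;t^{b_{ij}}\prod_ks_k^{2(a_k(i)+a_k(j))}.\tag{4}$$

Order $\mathbb Z^n$ lexicographically.

**Claim.** *If $a(i)$ is maximal, then $b_{ij}\le b_{ii}$ and $b_{ji}\le b_{ii}$ for all $j$. If $a(i)$ is minimal, the reverse inequalities hold.*

Suppose that $a(i)$ is maximal and $w=b_{ij}-b_{ii}>0$. Translate, and rotate by $\pi$ if necessary, so that $z_i=0$ and $z_i'>0$. Work in the universal cover of $\mathbb C\setminus\{0\}$, with polar coordinates $(\rho,\theta)\in(0,\infty)\times\mathbb R$. Let $E$ be the component of the preimage of $F\setminus\{0\}$ lying on $\theta=w\pi$.

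Lift the subarc of $N'$ from $z_i'$ to $z_j'$, starting at $(z_i',0)$. The lift ends on $E$. Stop it when it first meets $E$. This happens above a point $z_k'$ with $k\ne i$.

Choose $\delta>0$ so that the disc $|z|\le\delta$ misses $N'$ and the punctures. Close up the lifted path in three steps:

1. follow $E$ to $(\delta,w\pi)$;
2. descend the line $\rho=\delta$ to $(\delta,0)$;
3. follow $\theta=0$ to $(z_i',0)$.

The resulting closed curve is simple, because $N'$ meets $[z_i,z_i']$ only at $z_i'$. It lies in $\rho\ge\delta$ and descends along $\rho=\delta$, so it is positively oriented. Consequently, the winding number of its projection about a puncture equals the number of lifts of that puncture which it encloses.

In $\mathbb C\setminus\{p_1,\dots,p_n\}$, the projection is homotopic to the loop that follows $N'$ from $z_i'$ to $z_k'$ and returns along $F$. The winding numbers of this loop are the coordinates of $a(k)-a(i)$. They are nonnegative, so they all vanish by maximality of $a(i)$. The simple curve therefore encloses no lift of a puncture, and the loop is null-homotopic. This contradicts (MP).

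Exchanging $N$ and $N'$ gives $b_{ji}\le b_{ii}$. If $a(i)$ is minimal and $w<0$, the same construction gives a negatively oriented curve and the same contradiction. The claim follows.

Now order the monomials in (4) lexicographically by their exponents of $s_1,\dots,s_n,t$. Suppose that $(i,j)$ contributes the largest monomial. Then $a(i)$ and $a(j)$ are both maximal. The claim gives $b_{ii},b_{jj}\ge b_{ij}$, and maximality forces equality.

The sign of this contribution is thus $(-1)^{b_{ij}}$, which depends only on the monomial. So the largest monomial does not cancel. Likewise, the smallest does not cancel. ∎

### Proof of Proposition 3

Suppose that the characteristic polynomial of $M=M_2(\beta)$ is independent of $s_1$. By Cayley–Hamilton, every $M^k$ with $k\ge0$ is a linear combination of $1,M,\dots,M^{d-1}$ with coefficients independent of $s_1$.

Let $D_+$ be the part of $D$ cut off by $N$ that contains $p_2,\dots,p_n$. Choose $F\subset D_+$, and let $F_k$ be $\beta^kF$ in minimal position. The exponents of $s_1$ in $\lambda(\beta^k[F])$ are bounded independently of $k$. By Lemma 4 there is an integer $B\ge1$ such that, for every $k$, the function $a_1$ takes at most $B$ values on the crossings of $F_k$ with $N$.

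Take the cyclic cover of the sphere of degree $e>B$, branched at $p_1$ and $\infty$. Mark all preimages of punctures. The pseudo-Anosov representative of $\beta$ lifts to a pseudo-Anosov map $\tilde\beta$. The disc $D_+$ has $e$ disjoint lifts, which contain lifts $F^{(1)},\dots,F^{(e)}$ of $F$.

The arc $\tilde\beta^kF^{(1)}$ is isotopic to a lift of $F_k$. On this lift, two crossings with the same value of $a_1$ lie on the same lift of $N$. Hence the lift of $F_k$ meets at most $B$ of the lifts of $D_+$. It is therefore disjoint from some $F^{(j)}$.

Let $\gamma_j$ be the essential curve bounding a regular neighbourhood of $F^{(j)}$. We have shown that for each $k$ there is a $j$ with $i(\tilde\beta^k\gamma_1,\gamma_j)=0$. But $\tilde\beta$ is pseudo-Anosov, so $i(\tilde\beta^k\gamma_1,\gamma_j)\to\infty$ for every $j$ [FM, Ch. 14]. This is a contradiction. ∎

**Corollary 5.** *A pseudo-Anosov $\beta\in P_n$ with $l_{1k}(\beta)=0$ for all $k$ is not tame.*

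*Proof.* For $2\le i<j$, the braid $A_{ij}$ is a word in $\sigma_2,\dots,\sigma_{n-1}$, so its matrix does not involve $s_1$. By (2), $X_2(\beta;u)$ is independent of $u_1$. Thus (3) would contradict Proposition 3. ∎

## 5. Proof of Theorem A

We reduce the general case to Corollary 5. The first step uses the relation with $SL_2(\mathbb Z)$ exploited in [AMU].

**Lemma 6.** *If $\beta\in P_3$ is tame, then two of its three linking numbers are equal.*

*Proof.* For purely imaginary $u$, the matrices $M_1(\beta;ku)$ are bounded independently of $k\geq 1$. By (3), the spectral radius of $M_1(\beta;ku)$ is the $k$-th power of that of $M_1(\beta;u)$. So the latter is at most $1$.

Take all $s_i=\sqrt{-1}$. The reduced Burau representation at $-1$ induces the standard isomorphism $B_3/\langle\Delta^2\rangle\cong PSL_2(\mathbb Z)$, and it sends $P_3$ into $\Gamma(2)$. An element of $\Gamma(2)$ with spectral radius at most $1$ is unipotent up to sign. Hence $\beta$ is conjugate in $B_3$ to some $\sigma_1^{2k}\Delta^{2j}$. The linking numbers of this braid are $k+j,\,j,\,j$. ∎

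The next lemma is a form of the four-point characterization of weighted trees; compare [BS].

**Lemma 7.** *Let $n\ge2$. Let $l_{ij}=l_{ji}$ be real numbers, defined for distinct $i,j\in\{0,\dots,n\}$, with $l_{0i}=0$. Suppose that for any four distinct indices, two of the sums*
$$l_{ij}+l_{km},\qquad l_{ik}+l_{jm},\qquad l_{im}+l_{jk}\tag{5}$$
*are equal. Then there are distinct $i,j\ge1$ with $l_{ik}=l_{jk}$ for all $k\ne i,j$.*

*Proof.* Call such $i,j$ *twins*. Condition (5) with one index equal to $0$ says that every triangle in $\{1,\dots,n\}$ has two equal labels. We use induction on $n$; the case $n=2$ is trivial.

Put $v=n$, and let $a,b$ be twins for the system with $v$ removed. If $l_{va}=l_{vb}$, we are done. Otherwise, after exchanging $a$ and $b$ if necessary,
$$l_{ab}=l_{vb}=x,\qquad l_{va}=y\ne x.$$

Let $K$ be the set of $k\notin\{0,a,b,v\}$ with $l_{vk}\ne l_{ak}$. For $k\in K$, the triangles $avk$ and $bvk$ show that $\{l_{ak},l_{vk}\}=\{x,y\}$. If $l_{ak}=y$, the three sums for $\{a,b,v,k\}$ are $2x,\,2y,\,x+y$, which are distinct. Therefore
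$$l_{ak}=l_{bk}=x,\qquad l_{vk}=y\qquad(k\in K).$$

Put $U=K\cup\{a,v\}$. We claim that for each $u\notin U$, the value $l_{ku}$ is the same for all $k\in U$. This is clear for $u=0$ and $u=b$.

For any other $u$, we have $l_{vu}=l_{au}=l_{bu}=:\gamma$. Suppose that $l_{ku}=\delta\ne\gamma$ for some $k\in K$. Condition (5) for $\{a,k,v,u\}$ gives $x+\gamma=y+\delta$. For $\{b,k,v,u\}$ it gives $x+\delta=y+\gamma$. Adding these gives $x=y$, a contradiction. This proves the claim.

Since $2\le|U|<n$, induction gives twins for $U\cup\{0\}$. By the claim, they are twins for the whole system. ∎

Let $\Pi$ be the set of punctures of $S$, and let $f$ be a pure mapping class. For each ordered subset $\Pi'\subset\Pi$ with at least four elements, fix an orientation-preserving identification of $(S^2,\Pi')$ with the standard marked sphere. We send the first point to $\infty$ and the others, in order, to $p_1,p_2,\dots$.

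Forget the punctures outside $\Pi'$. The image of $f$ has a unique lift to a pure braid with $l_{12}=0$. Call it $\beta_{\Pi'}(f)$. Each of the finitely many maps $\beta_{\Pi'}$ is a homomorphism.

**Proposition 8.** *If $f$ is pure and has a pseudo-Anosov piece, then some $\beta_{\Pi'}(f)$ is not tame.*

*Proof.* Disjoint essential curves that partition the punctures in the same way are isotopic. So $f$ preserves each curve and each piece of its canonical reduction. Keep the punctures of a pseudo-Anosov piece and one puncture in each complementary disc, and forget the rest. The resulting class is pseudo-Anosov. We may therefore assume that $f$ is pseudo-Anosov.

Put a puncture $0$ at infinity, lift $f$ to a braid with linking numbers $l_{ij}$, and set $l_{0i}=0$. The integer
$$w(i,j;k,m)=l_{ik}+l_{jm}-l_{jk}-l_{im}$$
is the winding number of the cross-ratio
$$\frac{(z_i-z_k)(z_j-z_m)}{(z_j-z_k)(z_i-z_m)}$$
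along the loop in moduli space that represents $f$. It is thus independent of the lift and of the choice of point at infinity. It is also unchanged when other punctures are forgotten. The differences of the sums in (5) are numbers of this form.

Suppose that every $\beta_{\Pi'}(f)$ is tame. Lemma 6, applied to the four-element subsets, gives the hypothesis of Lemma 7. So there are punctures $i,j$ with $w(i,j;k,m)=0$ for all $k,m$.

Reorder $\Pi$ so that $j$ is at infinity and $i$ is the first strand. The vanishing now says that $l_{1k}$ is independent of $k$. Since $l_{12}=0$ for the lift $\beta_\Pi(f)$, all its linking numbers $l_{1k}$ vanish. This contradicts Corollary 5. ∎

**Proof of Theorem A.** Suppose that $h$ has a pseudo-Anosov piece. Let $f=h^{|\Pi|!}$, which is pure. By Proposition 8, some $\beta=\beta_{\Pi'}(f)$ is not tame. The pure subgroup has finite index, so $|\beta|=O(|h|)$.

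Forgetting a puncture corresponds to giving it colour $0$. Hence Proposition 2(1) proves part 1.

Proposition 2(2) gives infinite order whenever $\varphi(r)/\ell(r)\ge C_2|h|$, for a constant $C_2$. The left side is at least a positive constant times $r/\log^2r$. For prime $r$ it is at least a positive constant times $r$. This proves part 2.

For part 3, two cases remain. If $h$ is not pure, it moves some pair of holes. It then moves the nonzero summand in which that pair has colour $2$ and all other holes have colour $0$.

If $h$ is pure and has no pseudo-Anosov piece, it is a multitwist, because pure mapping class groups of spheres are torsion-free. Choose a curve about which it twists $k\ne0$ times. Extend the twisting curves to a pants decomposition, and consider the four-holed sphere around the chosen curve. Keep one puncture beyond each of its four boundary curves and forget the rest.

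The image of $h$ is $T^k$ for an essential Dehn twist $T$. One of the homomorphisms $w$ takes the value $\pm k$ on $h$, so $|k|=O(|h|)$. With colours $(2,2,2,2)$ and $r\ge5$, the operator $T^k$ has two eigenvalues with ratio $A^{8k}$. This ratio differs from $1$ when $r>2|k|$. ∎

## 6. Other Lie algebras and other surfaces

**Corollary 9.** *Let $\mathfrak g$ be a complex simple Lie algebra with dual Coxeter number $h^\vee$. Parts 1 and 2 of Theorem A hold for the Reshetikhin–Turaev representations of $\mathfrak g$ at level $k$. Here $r=k+h^\vee$, the colours are dominant weights, and $C$ also depends on $\mathfrak g$.*

*Proof.* Only Lemma 1 needs to be replaced. Let $\alpha$ be a long simple root and $\omega$ its fundamental weight. The corresponding copy of quantum $\mathfrak{sl}_2$ has parameter $\xi=e^{\pi i/r}$.

Colour the strands by $c_i\omega$, with $c_i\geq2$ and $|c|\le k/6$. Comarks are at most $6$, so $|c|\omega$ lies in the level $k$ alcove. The tensor product then decomposes classically, and its spaces of highest weight vectors are the TQFT spaces [BK, §3.3].

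Consider the weight space of weight $|c|\omega-m\alpha$, for $m\le2$. It is obtained from the highest weight vectors of the factors using only the lowering operator of $\alpha$. On it, the only terms of the $R$-matrix that act are the Cartan factor and the terms involving only $\alpha$. After normalizing on the highest weight vector, the braiding is (1), with $q=\xi$ and $s_i=\xi^{c_i}$.

The raising operators of the other simple roots vanish on this weight space. So $H_m$ is its space of highest weight vectors for $\mathfrak g$. Thus Lemma 1 holds with $r-2$ replaced by $k/6$, which changes only the constants in Proposition 2. ∎

**Proof of Theorem B.** Pass to a power of $h$ that preserves $S$, every complementary component, and all their boundary curves. Let $c$ be the even colouring of $\partial S$ given by Theorem A(1). Let $Q$ be the closure of $Y\setminus S$.

By the gluing formula, $V_A(S;c)\otimes V_A(Q;c,c')$ is an invariant summand of $V_A(Y;c')$, and $h$ acts on it as a tensor product. It suffices to find $c'$ such that the second factor is nonzero for all large $r$.

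Suppose first that $Q$ is connected, planar and disjoint from $\partial Y$. Then $Q$ is a copy of $S$, and $V_A(Q;c)\ne0$ because $V_A(S;c)\ne0$.

Otherwise, every component of $Q$ has positive genus or meets $\partial Y$. In a trivalent graph dual to a suitable pants decomposition of the component, fuse the incoming colours successively to their sum $\sigma$. End the resulting edge either on a component of $\partial Y$ coloured $\sigma$ or on a loop coloured $\sigma$. Give everything else colour $0$. Since $\sigma$ is even and independent of $r$, this colouring is admissible for large $r$. ∎

## 7. Proof of Theorem C

Let $Y$ be closed of genus $g\ge3$. The group $J_k$ is the kernel of the outer action of $\mathcal M(Y)$ on the largest $k$-step nilpotent quotient of $\pi_1Y$. Let $\Gamma_1=J_1$ and $\Gamma_{k+1}=[J_1,\Gamma_k]$.

Recall that $\mathcal M(Y)$ is perfect with trivial centre and that $J_1$ is torsion-free [FM]. We also use the following results.

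**(J)** The group $J_1$ is finitely generated, and $J_2/\Gamma_2$ is finite (Johnson [Jo]).

**(H)** For $g\ge6$, the kernel of $(\Gamma_2/\Gamma_3)\otimes\mathbb Q\to(J_2/J_3)\otimes\mathbb Q$ is a one-dimensional trivial $\mathcal M(Y)$-module. It is central in the Lie algebra $\bigoplus_k(\Gamma_k/\Gamma_{k+1})\otimes\mathbb Q$ (Hain [H]; see also [MSS]).

**(GM)** Let $p\ge5$ be prime, $\zeta$ a primitive $p$-th root of unity, $\mathcal O=\mathbb Z[\zeta]$ and $\eta=1-\zeta$. The $SO(3)$ representation of level $p$ is realized on a free $\mathcal O$-module $\mathcal S^{ev}\oplus\mathcal S^{odd}$, as a representation of a central extension whose kernel acts by powers of $\zeta$. The $\mathcal O$-span of its image consists of all block matrices
$$\begin{pmatrix}a&\eta b\\c&d\end{pmatrix}$$
with $a,b,c,d$ over $\mathcal O$ (Gilmer–Masbaum [GM1, Theorem 2.4]). Modulo $\eta$, the two diagonal blocks factor through $Sp(2g,\mathbb F_p)$ [GM1, GM2].

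Adjoin $\varpi$ with $\varpi^2=\eta$, and multiply the basis of $\mathcal S^{odd}$ by $\varpi^{-1}$. The matrices become
$$\begin{pmatrix}a&\varpi b\\\varpi c&d\end{pmatrix},\qquad a,b,c,d\text{ over }\mathcal O.\tag{6}$$

Let $G_k$ be the group of invertible matrices over $\mathcal O[\varpi]$ congruent to $1$ modulo $\varpi^k$. Then $[G_j,G_k]\subset G_{j+k}$. By (GM), the matrices of elements of $J_1$ lie in $G_1$. Hence each element of $\Gamma_k$, for $k\ge2$, has a matrix in $G_k$ of determinant $1$.

**Claim.** *There is a positive power $z$ of $h$, independent of $p$, that has a matrix $Z\in G_3$ whose determinant is a root of unity.*

If $h\in[J_1,J_2]$, then (J) and the bilinearity of commutators modulo $\Gamma_3$ show that a power of $h$ lies in $\Gamma_3$. This proves the claim in that case.

Now let $h\in J_3$ and $g\ge6$. By (J), a power of $h$ lies in $\Gamma_2$, and the torsion of each $\Gamma_k/\Gamma_{k+1}$ is finite. By (H), a further power $z\in\Gamma_2$ satisfies
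$$[x,z]\in\Gamma_3\quad(x\in\mathcal M(Y)),\qquad[y,z]\in\Gamma_4\quad(y\in J_1).\tag{7}$$

Choose a matrix $Z=1+\varpi^2X$ for $z$, of determinant $1$. Use a bar for reduction modulo $\varpi$. By (6), the off-diagonal blocks of $Z$ are in fact divisible by $\varpi^3$, so $\bar X$ is block diagonal.

Let $R_x$ be a matrix for $x\in\mathcal M(Y)$. The first relation in (7) gives
$$\bar R_x\bar X\bar R_x^{-1}=\bar X+\kappa(x)\cdot1$$
for some $\kappa(x)\in\mathbb F_p$. The map $\kappa$ is a homomorphism, so it vanishes because $\mathcal M(Y)$ is perfect. By (GM), the $\bar R_x$ span all block diagonal matrices. Therefore $\bar X=\operatorname{diag}(\mu\cdot1,\nu\cdot1)$ with $\mu,\nu\in\mathbb F_p$.

For $y\in J_1$, write $R_y=1+\varpi U_y$. The matrix $\bar U_y$ has zero diagonal blocks, and
$$R_yZR_y^{-1}Z^{-1}\equiv1+\varpi^3(U_yX-XU_y)\pmod{\varpi^4}.$$
By (7), the left side lies in $\zeta^jG_4$ for some $j$. It also lies in $G_3$, so $\zeta^j=1$. Thus $\bar U_y$ commutes with $\bar X$.

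If some $\bar U_y$ is nonzero, it follows that $\mu=\nu$. If every $\bar U_y$ is zero, then the matrices of $J_1$ lie in $G_2$, so $Z\in\zeta^jG_4$ for some $j$, and again $\mu=\nu$. Since $\zeta^j\equiv1-j\varpi^2\pmod{\varpi^4}$, multiplying $Z$ by a power of $\zeta$ puts it in $G_3$. This proves the claim.

Suppose that $h$ has finite projective order at level $p$. Then $Z$ has finite order, because its determinant is a root of unity. Each eigenvalue $\epsilon$ of $Z$ is a root of unity for which $(\epsilon-1)/\varpi^3$ is an algebraic integer. For a root of unity $\epsilon\ne1$, the $p$-adic valuation of $\epsilon-1$ is at most that of $\eta=\varpi^2$. Hence every eigenvalue is $1$, and $Z=1$.

But $z$ is non-central and independent of $p$. By asymptotic faithfulness of the $SO(3)$ representations ([FWW]; see also [D, §3]), it acts non-scalarly for all large $p$. So $h$ has infinite order for all large $p$. ∎
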